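\documentclass[a4paper]{amsart}

\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}

\title[Bounded solutions of fractional equations on the line]{All bounded solutions of the fractional Allen--Cahn and Peierls--Nabarro equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
For every $s\in(0,1)$ we find all bounded solutions of
$$(-\Delta)^s u=f(u)\quad\text{in }\R$$
when $f(u)=u-u^3$, when $f(u)=\sin(\pi u)$, and whenever $f$ is odd with $f(t)/t$ strictly decreasing for $t>0$. Each solution is monotone or is a translate of a member of a one-parameter family of symmetric periodic waves. This proves, for these nonlinearities, a conjecture of Sol\`a-Morales which had been verified only for two integrable equations with $s=1/2$. We also show that a bounded solution is determined by its value and its derivative at one point, and we describe the sign-changing solutions of the Dirichlet problem in the half-line.
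\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the bounded solutions of the autonomous nonlocal equation
\begin{equation}\label{P}\tag{$P$}
(-\Delta)^s u=f(u)\quad\text{in }\R,
\end{equation}
where $0<s<1$, the function $f$ is locally Lipschitz, and
$$
(-\Delta)^s u(x)=c_s\,\mathrm{P.V.}\!\int_\R\frac{u(x)-u(\xi)}{|x-\xi|^{1+2s}}\,d\xi,
\qquad c_s=\frac{4^s s\,\Gamma(s+\frac12)}{\sqrt\pi\,\Gamma(1-s)} .
$$
We impose no condition on the sign, symmetry, stability or behavior at infinity of $u$. Bounded distributional solutions are of class $C^1$ and satisfy \eqref{P} pointwise (see \cite{Si}), so the notion of solution is immaterial. We write $F(t)=\int_0^tf$.

For $s=1$ the classification is elementary. By uniqueness for the initial value problem, a solution of $-u''=f(u)$ is even about each of its critical points. A bounded solution is therefore monotone, or symmetric with a single extremum, or periodic. The orbits lie on the level curves of the energy $\frac12(u')^2+F(u)$.

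Sol\`a-Morales asked whether the same three alternatives exhaust the bounded solutions of \eqref{P}. The question dates from the work \cite{CSM} of 2005. Cabr\'e, Csat\'o and Mas record it as a wide open conjecture in \cite[Section 1.1]{CCM}, and it is discussed again in the survey \cite[Section 5]{Ca}. According to \cite{CCM}, it is known in exactly two cases. Both have $s=\frac12$ and can be integrated explicitly by complex analysis: the Benjamin--Ono equation $f(u)=u^2-u$, treated by Amick and Toland \cite{AT}, and the Peierls--Nabarro equation $f(u)=\sin(\pi u)$, treated by Toland \cite{To}. Even for a solution known to be periodic, evenness and monotonicity on a half-period are posed as a question in \cite[Open problem 1.2]{CCM}.

The other available results concern solutions of a prescribed type. Monotone solutions, called layers, are well understood thanks to \cite{CSM,CS1,CS2,PSV}. Uniqueness theorems for positive decaying solutions are proved in \cite{FL} and, recently, in \cite{JZZ}. Periodic solutions are constructed in \cite{GZD,BGQ}, and periodic constrained minimizers are shown to be symmetric in \cite{CJ,CCM}. A complete classification has lately been obtained for a related problem, the singular solutions of the fractional Yamabe equation; see \cite{ADKRWY}. That problem reduces to an equation on the line for positive functions, with a different operator whose kernel decays exponentially. In the opposite direction, nonlocal equations with a suitably modulated coefficient have chaotic solutions \cite{DPV}.

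Our starting point is the paper of Barrios, Del Pezzo, Garc\'ia-Meli\'an and Quaas \cite{BDGQ} on the problem
\begin{equation}\label{P+}\tag{$P_+$}
\begin{cases}
(-\Delta)^s u=f(u)&\text{in }(0,+\infty),\\
\ \ u=0&\text{in }(-\infty,0].
\end{cases}
\end{equation}
Using a nonlocal energy, they proved that the \emph{positive} bounded solutions of \eqref{P+} are classified just as for $s=1$. They identified the absence of initial value problems as a basic obstacle in the one-dimensional theory. For positive solutions, maximum principles make up for it. Here we deal with oscillating solutions, which cannot be ordered.

\medskip

We now state our results. The hypothesis on the nonlinearity is
\begin{equation}\label{f1}\tag{$f_1$}
\begin{gathered}
f\text{ is Lipschitz and odd in }[-1,1],\qquad f(1)=0,\\
f(t)/t\text{ is strictly decreasing in }(0,1].
\end{gathered}
\end{equation}
We put
$$
\lambda_0=\lim_{t\to0^+}\frac{f(t)}{t}\in(0,+\infty),\qquad L_0=\pi\lambda_0^{-\frac1{2s}} .
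$$
Constants are counted among the monotone functions.

\begin{theorem}\label{thm:main}
Let $0<s<1$ and assume \eqref{f1}.
\begin{enumerate}[\rm(a)]
\item For each $L>L_0$ there is exactly one solution $v_L$ of \eqref{P} with $|v_L|\le1$ which is odd about the points $\pm L/2$ and positive between them. It is even, $2L$-periodic and satisfies $v_L'<0$ in $(0,L)$. The map $L\mapsto v_L(0)$ is an increasing bijection from $(L_0,+\infty)$ onto $(0,1)$.
\item Every solution of \eqref{P} with $|u|\le1$ is either monotone or equal to $v_L(\cdot-h)$ for some $L>L_0$ and $h\in\R$.
\item If $f$ is also $2$-periodic, then every bounded solution of \eqref{P} is either monotone or equal to $2k+v_L(\cdot-h)$ for some $k\in\Z$, $L>L_0$ and $h\in\R$.
\end{enumerate}
\end{theorem}

The rest of the classical phase portrait is recovered under the additional assumption
\begin{equation}\label{f2}\tag{$f_2$}
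f\in C^2([-1,1]),\qquad f'(1)<0 .
\end{equation}
In this case \eqref{P} has a unique increasing solution $\omega$ with $\omega(0)=0$ and $\omega(\pm\infty)=\pm1$, by \cite[Theorem 2.4]{CS2}. We write the energy of \cite{BDGQ} in the form
\begin{equation}\label{energy}
E[u](a)=F(u(a))+(1+2s)c_s\iint_{\xi<a<x}\frac{(u(x)-u(a))(u(a)-u(\xi))}{(x-\xi)^{2+2s}}\,d\xi\,dx .
\end{equation}
It does not depend on $a$ when $u$ is a solution (Lemma \ref{lem:energy}).

\begin{theorem}\label{thm:phase}
Let $0<s<1$, assume \eqref{f1} and \eqref{f2}, and consider the solutions of \eqref{P} with $|u|\le1$.
\begin{enumerate}[\rm(a)]
\item Up to translations, they are $0$, $\pm1$, $\pm\omega$ and $v_L$, $L>L_0$.
\item We have $E[0]=0$ and $E[\pm1]=E[\pm\omega]=F(1)$. The map $L\mapsto E[v_L]$ is an increasing bijection from $(L_0,+\infty)$ onto $(0,F(1))$.
\item If two of them satisfy $u_1(x_0)=u_2(x_0)$ and $u_1'(x_0)=u_2'(x_0)$ at some point $x_0$, then $u_1\equiv u_2$.
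\end{enumerate}
\end{theorem}

Thus uniqueness for the initial value problem does hold in this class of entire solutions. For the model equations the restriction $|u|\le1$ can be dropped.

\begin{corollary}\label{cor:models}
Let $0<s<1$.
\begin{enumerate}[\rm(a)]
\item The bounded solutions of $(-\Delta)^su=u-u^3$ in $\R$ are, up to translations, $0$, $\pm1$, $\pm\omega$ and $v_L$, $L>\pi$.
\item The bounded solutions of $(-\Delta)^su=\sin(\pi u)$ in $\R$ are, up to translations and the addition of an even integer, $0$, $1$, $\pm\omega$ and $v_L$, $L>\pi^{1-\frac1{2s}}$.
\item If $f$ is locally Lipschitz and odd, and $f(t)/t$ is strictly decreasing in $(0,+\infty)$, then every bounded solution of \eqref{P} is monotone or periodic. After a translation, each periodic solution is even and monotone on half of a period.
\end{enumerate}
\end{corollary}

Part (b) extends Toland's theorem to all $s$. To our knowledge, part (a) is new for every $s$, including $s=\frac12$. In that case it gives an exact count of solutions for a boundary reaction problem.

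\begin{corollary}\label{cor:disc}
Let $B$ be the unit disc in $\R^2$ and $\lambda>0$. Up to rotations, the problem
$$
\Delta U=0\ \text{ in }B,\qquad \partial_\nu U=\lambda(U-U^3)\ \text{ on }\partial B
$$
has exactly one classical solution with minimal angular period $2\pi/k$ for each integer $1\le k<\lambda$. Its only other solutions are $0$ and $\pm1$.
\end{corollary}

We finally return to \eqref{P+}. For a bounded solution, the limit
$$
\ell_0=\lim_{x\to0^+}\frac{u(x)}{x^s}
$$
exists by \cite{RS}. Under \eqref{f1}, Theorem 1.1 in \cite{BDGQ} gives a unique positive solution $u_*$ with supremum $1$. It is strictly increasing, and its value of $\ell_0$ is
\begin{equation}\label{lstar}
\ell_*=\frac{(2F(1))^{1/2}}{\Gamma(1+s)} .
\end{equation}
The next result covers solutions of arbitrary sign.

\begin{theorem}\label{thm:half}
Let $0<s<1$, assume \eqref{f1} and \eqref{f2}, and let $u\in C(\R)$ solve \eqref{P+} with $|u|\le1$. Then $|\ell_0|\le\ell_*$, and:
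\begin{enumerate}[\rm(a)]
\item if $\ell_0=\pm\ell_*$, then $u=\pm u_*$;
\item if $0<|\ell_0|<\ell_*$, then for every $r>0$
$$
\lim_{x\to+\infty}\ \min_{h\in\R}\|u(x+\cdot)-v_L(h+\cdot)\|_{L^\infty(-r,r)}=0,
$$
where $L$ is the unique number with $E[v_L]=\frac12\Gamma(1+s)^2\ell_0^2$;
\item if $\ell_0=0$, then $u\equiv0$.
\end{enumerate}
\end{theorem}

Our proof of Theorem \ref{thm:main} makes essential use of the oddness of $f$ (see Remark \ref{rem:odd}). It does not cover $f(u)=u^p-u$, and we make no claim about the conjecture for arbitrary $f$. Nor do we discuss existence or uniqueness of solutions of \eqref{P+} with a prescribed $\ell_0\in(0,\ell_*)$.

\medskip

Let us describe the method. To a bounded function $w$ we associate the potential
$$
\cP w(x,y)=\mathrm{const}\int_\R\frac{w(\xi)}{((x-\xi)^2+y^2)^{s+\frac12}}\,d\xi,\qquad y>0,
$$
which is its Caffarelli--Silvestre extension divided by $y^{2s}$. We show that $\cP(u-v)$ has no critical points when $u$ is any solution and $v\neq u$ is a monotone solution or one of the periodic waves. For this we maximize the critical value over all such pairs. Critical values tend to zero as $y\to+\infty$ because of the factor $y^{-2s}$. They also tend to zero as $y\to0$, because $u$ and $v$ solve the same equation. A positive supremum would thus be attained. But critical points of solutions of planar elliptic equations persist under perturbation, and a small change of $v$ raises the critical value. Once critical points are excluded, the intermediate value theorem identifies $u$ with one of the known solutions.

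Matching an unknown solution with a member of a known family, and exploiting the negative index of the resulting singularities, goes back to H.~Hopf's theorem on spheres of constant mean curvature; see \cite{GM} for a general form. Planar topology of the extension is also the basis of the oscillation estimate in \cite{FL}. As far as we know, the use of $\cP$ and the maximization of its critical values are new.

\medskip

In Section \ref{sec:existence} we construct the periodic waves and order them. Section \ref{sec:uniqueness} contains the theorem on critical points and the facts we need about the energy. The results above are proved in Section \ref{sec:proofs}. A perturbation lemma is left to the Appendix.

\section{Existence of periodic solutions}\label{sec:existence}

In this section and the next we assume \eqref{f1} and extend $f$ from $[-1,1]$ to a $2$-periodic function. The extension is odd and Lipschitz, and its zeros are the integers.

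\subsection{The resolvent and the extension}

Fix $\Lambda$ larger than the Lipschitz constant of $f$. Then $g(t)=f(t)+\Lambda t$ is odd and strictly increasing. Let $K$ be the kernel with Fourier transform $(\Lambda+|\zeta|^{2s})^{-1}$. It is even and positive, with integral $1/\Lambda$. A bounded function solves \eqref{P} if and only if
\begin{equation}\label{integral}
u=K*g(u).
\end{equation}
Since $K\in L^1(\R)$, the set
$$
\cS_R=\{u:\ u\text{ solves \eqref{P} and }|u|\le R\}
$$
is uniformly equicontinuous, and it is compact for locally uniform convergence. Convergence of functions on $\R$ is always understood in this sense.

For $\sigma>0$ and $y>0$ let
$$
P^\sigma_y(x)=p_\sigma\,\frac{y^{2\sigma}}{(x^2+y^2)^{\sigma+\frac12}},
$$
with $p_\sigma$ chosen so that the integral is one. These kernels are approximate identities as $y\to0$. The extension \cite{CaSi} of a bounded continuous function $w$ to the upper half-plane $\R^2_+$ is $W(x,y)=(P^s_y*w)(x)$. We always denote it by the corresponding capital letter. It satisfies $\operatorname{div}(y^{1-2s}\nabla W)=0$. If $u$ is a bounded solution of \eqref{P}, then
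\begin{equation}\label{conjugate}
y^{1-2s}U_y(\cdot,y)=-\kappa_s\,P^{1-s}_y*f(u),\qquad \kappa_s=\frac{2^{1-2s}\Gamma(1-s)}{\Gamma(s)} .
\end{equation}
This is the conjugate equation of \cite{CaSi}. To check it, recall that the Fourier transform of $P_y^\sigma$ is $\frac{2^{1-\sigma}}{\Gamma(\sigma)}r^\sigma\mathsf K_\sigma(r)$, where $r=y|\zeta|$ and $\mathsf K_\sigma$ is the modified Bessel function. The identity $(r^s\mathsf K_s)'=-r^s\mathsf K_{1-s}$ gives $y^{1-2s}\partial_yP^s_y=-\kappa_s(-\Delta)^sP^{1-s}_y$, and \eqref{conjugate} follows.

Given a bounded open interval $I$ and a bounded function $\psi$ on $I$, let $\psi^I$ be the extension of $\psi$ to $\R$ which is odd about both endpoints of $I$.

\begin{lemma}\label{lem:kernel}
Let $k$ be either $K$ or $P^s_y$. Let $\psi\ge0$ be bounded in $I$ and not zero almost everywhere.
\begin{enumerate}[\rm(a)]
\item $k*\psi^I>0$ in $I$.
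\item If $I\subsetneq J$, and $\widetilde\psi$ is bounded and positive in $J$ with $\psi\le\widetilde\psi$ in $I$, then $k*\psi^I<k*\widetilde\psi^J$ in $I$.
\item If $I=(-L/2,L/2)$ and $\psi$ is even and nonincreasing in $|x|$, then $k*\psi^I$ is even and decreasing in $[0,L]$. Its derivative is negative at each point of $(0,L)$ where it exists.
\end{enumerate}
\end{lemma}

\begin{proof}
Both kernels have the form $\int_0^\infty G_\tau\,m(d\tau)$, where $G_\tau$ is the heat kernel and $m\ne0$ is a finite positive measure on $(0,+\infty)$. For $K$ this follows from Bernstein's theorem, because $r\mapsto(\Lambda+r^s)^{-1}$ is completely monotone and vanishes at infinity. For $P^s_y$ the measure is a multiple of $e^{-y^2/4\tau}\tau^{-1-s}d\tau$ (see \cite{ST}). It is therefore enough to consider $k=G_\tau$; the assertion on the derivative passes to $k$ by Fatou's lemma.

The function $G_\tau*\psi^I$ solves the heat equation in $I$ with zero boundary values and initial datum $\psi$. Hence (a) and (b) follow from the strong parabolic maximum principle. In (c), the function $\psi^I$ is even about $0$ and $L$, and it is nonincreasing and nonconstant in $(0,L)$. Its derivative is a measure which is odd about $0$ and $L$, and nonpositive and nontrivial in $(0,L)$. The argument for (a), applied in $(0,L)$, gives $(G_\tau*\psi^I)'<0$ there.
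\end{proof}

\subsection{An ordered curve of even solutions}

Periodic solutions of the following kind were obtained variationally in \cite{GZD}; see also \cite{BGQ,CJ}. We use monotone iteration, which also yields the ordering we need.

\begin{lemma}\label{lem:family}
Part {\rm(a)} of Theorem \ref{thm:main} holds. Moreover:
\begin{enumerate}[\rm(i)]
\item $\partial_xV_L(x,y)=0$ if and only if $x\in L\Z$;
\item if $L_0<L<L'$, then $0<V_L<V_{L'}<1$ for $|x|<L/2$, $y>0$;
\item $v_L$ depends continuously on $L$, tends to $0$ as $L\to L_0$, and tends to $1$ as $L\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a solution $v$ of \eqref{P} \emph{adapted to} $I$ if it is odd about the endpoints of $I$ and $0\le v\le1$ in $I$.

\smallskip
\noindent{\it Step 1. Existence.} Let $I=(-L/2,L/2)$ with $L>L_0$. Define functions on $I$ by $\psi_0=1$ and $\psi_{n+1}=K*(g(\psi_n))^I$. We have $0\le\psi_1\le1$, so the sequence is nonnegative and nonincreasing by Lemma \ref{lem:kernel}(a). Since $g$ is odd, the odd extension of its limit satisfies \eqref{integral}. We obtain a solution $v_L$ adapted to $I$. By induction, every solution adapted to $I$ lies below each $\psi_n$, hence below $v_L$, in $I$.

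Choose $\varepsilon\in(0,1)$ with $f(\varepsilon)/\varepsilon\ge(\pi/L)^{2s}$ and let $\phi(x)=\varepsilon\cos(\pi x/L)$. Then $g(\phi)\ge(\Lambda+(\pi/L)^{2s})\phi$ in $I$, so $K*g(\phi)\ge\phi$ in $I$. By induction, $v_L\ge\phi>0$ in $I$.

By Lemma \ref{lem:kernel}(c), all the $\psi_n$ are even and nonincreasing in $|x|$, and so is the restriction of $v_L$ to $I$. Applying the same lemma to $v_L=K*g(v_L)$ and $V_L=P^s_y*v_L$, we get $v_L'<0$ and $\partial_xV_L<0$ for $0<x<L$. Since $v_L$ is even and $v_L(x+L)=-v_L(x)$, assertion (i) follows.

\smallskip
\noindent{\it Step 2. Uniqueness.} We use the argument of \cite{BO}. Let $v\not\equiv0$ be adapted to $I$. Then $0<v\le v_L$ in $I$. Convolution with $K$ is symmetric on $2L$-periodic functions, so $\int_Iv\,g(v_L)=\int_Iv_L\,g(v)$. That is,
$$
\int_Iv\,v_L\Big(\frac{f(v)}{v}-\frac{f(v_L)}{v_L}\Big)dx=0,
$$
and \eqref{f1} gives $v=v_L$. If instead $v$ is adapted to $I=(-L_0/2,L_0/2)$, testing with $\cos(\pi x/L_0)$ gives
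$$
\int_I(\lambda_0v-f(v))\cos(\pi x/L_0)\,dx=0,
$$
so $v\equiv0$.

\smallskip
\noindent{\it Step 3. Comparison.} Let $I\subsetneq J$ be intervals of length larger than $L_0$, not necessarily concentric. Let $v_I$ and $v_J$ be the nontrivial solutions adapted to them. Comparing the iterations of Step 1 by Lemma \ref{lem:kernel}(b), we find $v_I\le v_J$ in $I$. One more application of that lemma gives
\begin{equation}\label{nested}
v_I<v_J\ \text{ in }I,\qquad V_I<V_J\ \text{ in }I\times(0,+\infty).
\end{equation}
Together with Lemma \ref{lem:kernel}(a), this proves (ii). It also shows that $v_L(0)$ is strictly increasing in $L$ and less than $1$.

\smallskip
\noindent{\it Step 4. Continuity.} Let $L_n\to L\in[L_0,+\infty)$. Any limit of a subsequence of $v_{L_n}$ is adapted to $(-L/2,L/2)$. If $L>L_0$, it is nontrivial by Step 3. By Step 2, it equals $v_L$ when $L>L_0$ and $0$ when $L=L_0$.

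Now let $L_n\to+\infty$ and $v_{L_n}\to v$. Set $M=\sup_Lv_L(0)\in(0,1]$, so that $v\le M$. Given $x$ and $L$, the interval of length $L$ centered at $x$ is contained in $(-L_n/2,L_n/2)$ for large $n$. Thus $v(x)\ge v_L(0)$ by \eqref{nested}. It follows that $v\equiv M$, so $f(M)=0$ and $M=1$. This proves (iii) and the last assertion of Theorem \ref{thm:main}(a).
\end{proof}

We relabel these solutions by their value at the origin. For $t\in(0,1)$ let $\varphi_t$ be the wave $v_L$ with $v_L(0)=t$, and let $\varphi_0\equiv0$, $\varphi_1\equiv1$. Extend the definition to all $t\in\R$ by
$$
\varphi_{-t}=-\varphi_t,\qquad \varphi_{t+2}=\varphi_t+2 .
$$
Each $\varphi_t$ is an even solution of \eqref{P} with $\varphi_t(0)=t$, and it is constant if and only if $t\in\Z$. By Lemma \ref{lem:family}, the map $t\mapsto\varphi_t$ is continuous, and the extensions satisfy
\begin{equation}\label{order}
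\Phi_t<\Phi_{t'}\quad\text{in }(-L_0/2,L_0/2)\times(0,+\infty)\quad\text{whenever }t<t'.
\end{equation}
For an odd integer $R\ge1$ we define the class of known solutions
$$
\cK_R=\{v\in\cS_R:\ v\text{ is monotone}\}\cup\{\varphi_t(\cdot-h):\ |t|\le R,\ h\in\R\}.
$$
Both $\cK_R$ and $\cS_R$ are invariant under translations and change of sign, and $\cK_R\subset\cS_R$.

\begin{lemma}\label{lem:class}
The set $\cK_R$ is compact. If $v\in\cK_R$, $v\not\equiv-R$ and $z_0\in\R^2_+$, then there are a disc $D$ centered at $z_0$ and a sequence $v_n\in\cK_R$ such that $v_n\to v$ and $V_n<V$ in $D$ for all $n$.
\end{lemma}

\begin{proof}
Limits of monotone solutions are monotone. So, for compactness, it suffices to consider nonconstant functions $\varphi_{t_n}(\cdot-h_n)$ of minimal period $2L_n$. Such a function is monotone between consecutive extrema, and it is even about each extremum. Changing $t_n$ if necessary, we may take $h_n$ to be an extremum closest to the origin, so that $|h_n|\le L_n/2$. If $h_n$ is bounded, a subsequence converges to some $\varphi_t(\cdot-h)$. If $|h_n|\to\infty$, the $n$-th function is monotone in $(-|h_n|,|h_n|)$, and all limits are monotone solutions.

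Now write $z_0=(x_0,y_0)$. If $V_x(z_0)\ne0$, take $v_n=v(\cdot+1/n)$ or $v_n=v(\cdot-1/n)$, according to the sign of $V_x(z_0)$, with $n$ large. Suppose that $V_x(z_0)=0$. Then $v$ is not a nonconstant monotone function, because $P^s_y>0$. By Lemma \ref{lem:family}(i), $v=\varphi_t(\cdot-x_0)$ for some $t\in(-R,R]$; this includes the case where $v$ is constant. By \eqref{order}, we may take $v_n=\varphi_{t-1/n}(\cdot-x_0)$ with $n$ large.
\end{proof}

\section{Uniqueness}\label{sec:uniqueness}

\subsection{A potential without critical points}

For $w\in C(\R)\cap L^\infty(\R)$ we set
$$
\cP w(x,y)=y^{-2s}W(x,y)=p_s\int_\R\frac{w(\xi)}{((x-\xi)^2+y^2)^{s+\frac12}}\,d\xi .
$$
Differentiation under the integral sign shows that $\Theta=\cP w$ solves
\begin{equation}\label{axial}
\Theta_{xx}+\Theta_{yy}+\frac{1+2s}{y}\,\Theta_y=0\quad\text{in }\R^2_+,
\end{equation}
and that
\begin{equation}\label{dy}
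-\frac{y^{1+2s}}{2s}\,\partial_y\cP w=W-\frac{y}{2s}W_y=P_y^{1+s}*w .
\end{equation}
We shall use three simple properties.
\begin{enumerate}[(P1)]
\item $|\cP w|\le\|w\|_\infty\,y^{-2s}$. Since $\cP w$ is real analytic, it follows that it is not constant in any disc unless $w\equiv0$.
\item If $w\ge0$ and $w\not\equiv0$, then $\partial_y\cP w<0$ everywhere.
\item If $w_n\to w$ and the $w_n$ are uniformly bounded, then $\cP w_n\to\cP w$ in $C^1_{\rm loc}(\R^2_+)$.
\end{enumerate}

The next theorem is the core of the paper.

\begin{theorem}\label{thm:key}
Let $R\ge1$ be an odd integer, $u\in\cS_R$ and $v\in\cK_R$. If $\nabla\cP(u-v)$ vanishes at some point of $\R^2_+$, then $u\equiv v$.
\end{theorem}

\begin{proof}
Consider the set of critical values
$$
\cV=\big\{\cP(u-v)(z):\ u\in\cS_R,\ v\in\cK_R,\ u\not\equiv v,\ z\in\R^2_+,\ \nabla\cP(u-v)(z)=0\big\}.
$$
We must show that $\cV$ is empty. Changing the signs of $u$ and $v$ shows that $\cV=-\cV$.

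\smallskip
\noindent{\it Step 1. The set $\cV$ has no largest element.}

Let $\beta=\cP(u-v)(z_0)\in\cV$. Then $v\not\equiv-R$, since otherwise $u-v\ge0$ and (P2) would rule out critical points. Take $D$ and $v_n$ from Lemma \ref{lem:class}, and write
$$
\cP(u-v_n)=\Theta+\eta_n,\qquad \Theta=\cP(u-v),\qquad \eta_n=\cP(v-v_n).
$$
The function $\Theta$ is nonconstant in $D$ by (P1), and $\nabla\Theta(z_0)=0$. The functions $\eta_n$ are positive solutions of \eqref{axial} in $D$, and they tend to zero by (P3). By Lemma \ref{lem:perturb} in the Appendix, for large $n$ the function $\cP(u-v_n)$ has a critical value larger than $\beta$. Since $u\not\equiv v_n$ for large $n$, this value belongs to $\cV$.

\smallskip
\noindent{\it Step 2. The set $\cV$ is bounded, and its supremum is attained if it is positive.}

Let $\beta=\cP(u-v)(x,y)\in\cV$ and $w=u-v$. By \eqref{dy}, we have $W=\frac y{2s}W_y$ at the critical point. Together with \eqref{conjugate}, this gives two expressions for $\beta$:
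\begin{equation}\label{beta}
\beta=y^{-2s}\,(P^s_y*w)(x)=-\frac{\kappa_s}{2s}\,\big(P^{1-s}_y*(f(u)-f(v))\big)(x).
\end{equation}
The second one shows that $\cV$ is bounded.

Suppose that $\beta^*=\sup\cV>0$. Choose $\beta_n\in\cV$ with $\beta_n\to\beta^*$, and let $u_n$, $v_n$, $(x_n,y_n)$ be corresponding solutions and critical points. After translating $u_n$ and $v_n$ we have $x_n=0$. By (P1), $\beta_n\le2Ry_n^{-2s}$, so $y_n$ is bounded. Along a subsequence,
$$
u_n\to u\in\cS_R,\qquad v_n\to v\in\cK_R,\qquad y_n\to y^*\ge0 .
$$
Assume that $y^*=0$. The first expression in \eqref{beta} gives
$$
u(0)-v(0)=\lim_{n\to\infty}\big(P^s_{y_n}*(u_n-v_n)\big)(0)=\lim_{n\to\infty}\beta_ny_n^{2s}=0 .
$$
The second one then gives
$$
\beta^*=-\frac{\kappa_s}{2s}\big(f(u(0))-f(v(0))\big)=0,
$$
which is false. Hence $y^*>0$. By (P3), $(0,y^*)$ is a critical point of $\cP(u-v)$ with value $\beta^*$. As $\beta^*\ne0$, we have $u\not\equiv v$, so $\beta^*\in\cV$.

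\smallskip
\noindent{\it Completion of the proof.} If $\cV$ were nonempty, it would contain a nonnegative number by symmetry, and then a positive number by Step 1. By Step 2 it would have a largest element, contrary to Step 1.
\end{proof}

\begin{remark}\label{rem:odd}{\rm
The proof uses \eqref{f1} through the ordering \eqref{order}. This ordering says that, at every height, the extension of a wave rises above the crests and falls above the troughs as the amplitude grows. Letting $y\to+\infty$, we see that all the waves in a cell must have the same mean value. The oddness of $f$ guarantees this.
}\end{remark}

\subsection{The nonlocal energy}

In this subsection we also assume \eqref{f2}. The solutions in $\cS_1$ are then uniformly bounded in $C^2(\R)$; see \cite[Lemma 4.4]{CS1}. Write $E[u](a)=F(u(a))+\Psi[u](a)$ in \eqref{energy}. Expanding the square of
$$
u(x)-u(\xi)=(u(x)-u(a))+(u(a)-u(\xi)),
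$$
we find
\begin{equation}\label{psi}
\Psi[u](a)=\frac{(1+2s)c_s}{2}\iint_{\xi<a<x}\frac{(u(x)-u(\xi))^2}{(x-\xi)^{2+2s}}\,d\xi\,dx-\frac{c_s}{2}\int_\R\frac{(u(a)-u(\xi))^2}{|a-\xi|^{1+2s}}\,d\xi .
\end{equation}
So $E$ is the energy of \cite[Theorem 3.1]{BDGQ}. By dominated convergence, $E[u_n](a)\to E[u](a)$ whenever $u_n\to u$ and the $u_n$ are uniformly bounded in $\R$ and uniformly Lipschitz near $a$.

The conservation of $E$ is proved in \cite{BDGQ} for monotone solutions of \eqref{P+}. The following argument needs no monotonicity.

\begin{lemma}\label{lem:energy}
Let $u\in C(\R)$ satisfy $|u|\le1$, and let it be a $C^2$ solution of $(-\Delta)^su=f(u)$ in an open interval $J$. Then $E[u]$ is constant in $J$.
\end{lemma}

\begin{proof}
Define $\Psi_\varepsilon$ as in \eqref{energy}, with the kernel $(x-\xi+\varepsilon)^{-2-2s}$. The integrand vanishes for $x=a$ and for $\xi=a$. Hence, for $a\in J$,
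\begin{align*}
\Psi_\varepsilon'(a)&=(1+2s)c_s\,u'(a)\iint_{\xi<a<x}\frac{(u(x)-u(a))+(u(\xi)-u(a))}{(x-\xi+\varepsilon)^{2+2s}}\,d\xi\,dx\\
&=c_s\,u'(a)\int_\R\frac{u(x)-u(a)}{(|x-a|+\varepsilon)^{1+2s}}\,dx .
\end{align*}
As $\varepsilon\to0$, this converges to $-u'(a)(-\Delta)^su(a)=-(F(u))'(a)$, with locally uniform bounds in $J$. Since $\Psi_\varepsilon\to\Psi[u]$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:monotone}
The map $L\mapsto E[v_L]$ is an increasing bijection from $(L_0,+\infty)$ onto $(0,F(1))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:family}(iii), the map is continuous and has limits $E[0]=0$ and $E[1]=F(1)$. Let $v=v_L(\cdot-L/2)$. This function is odd, positive in $(0,L)$, and satisfies $v(x+L)=-v(x)$. We evaluate \eqref{energy} at $a=0$ and write the kernel as a Laplace transform:
\begin{align*}
E[v_L]&=(1+2s)c_s\int_0^\infty\!\!\int_0^\infty\frac{v(x)v(\xi)}{(x+\xi)^{2+2s}}\,d\xi\,dx\\
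&=\frac{c_s}{\Gamma(1+2s)}\int_0^\infty\tau^{1+2s}\left(\frac{1}{1+e^{-\tau L}}\int_0^Lv(x)e^{-\tau x}\,dx\right)^2d\tau .
\end{align*}
By \eqref{nested}, applied to the intervals $(0,L)\subset(0,L')$, the expression in parentheses is positive and strictly increasing in $L$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) is contained in Lemma \ref{lem:family}. A solution with $|u|\le1$ also solves the equation with the periodic extension of $f$. So (b) and (c) both follow if we show that $\cS_R=\cK_R$ for every odd integer $R\ge1$.

Let $u\in\cS_R$ be nonmonotone. Then $U_x$ vanishes at some point $z_0=(x_0,y_0)\in\R^2_+$. Indeed, otherwise $U_x$ would have a constant sign in $\R^2_+$, and letting $y\to0$ would show that $u$ is monotone. For $t\in[-R,R]$ put
$$
\Theta_t=\cP\big(u-\varphi_t(\cdot-x_0)\big).
$$
Since $\varphi_t$ is even, $\partial_x\Theta_t(z_0)=0$ for every $t$. The function $t\mapsto\partial_y\Theta_t(z_0)$ is continuous by (P3). Since $\varphi_{\pm R}\equiv\pm R$, property (P2) shows that it is negative at $t=-R$ and positive at $t=R$. Hence $\nabla\Theta_t(z_0)=0$ for some $t$. Theorem \ref{thm:key} gives $u=\varphi_t(\cdot-x_0)$.
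\end{proof}

For Theorem \ref{thm:phase} we need two known results.

The first is \cite[Theorem 2.4]{CS2}. Let $f\in C^{1,1}$. Then \eqref{P} has a solution with $u'>0$ and limits $b_-<b_+$ at $\mp\infty$ if and only if
\begin{equation}\label{layer}
f(b_\pm)=0\qquad\text{and}\qquad F<F(b_-)=F(b_+)\ \text{ in }(b_-,b_+).
\end{equation}
This solution is unique up to translations if $f'(b_\pm)<0$.

The second is the description of local asymptotics by Fall and Felli \cite[Theorems 1.1 and 4.1]{FF}. Let $W\not\equiv0$ be a finite energy solution of $\operatorname{div}(y^{1-2s}\nabla W)=0$ in a half-disc centered at the origin. Assume that $-y^{1-2s}W_y=q(x)W$ on $\{y=0\}$, with $q\in C^1$. Then there is $\gamma\ge0$ such that
\begin{equation}\label{blowup}
r^{-\gamma}W(r\,\cdot)\to W_0\quad\text{as }r\to0,\ \text{ locally uniformly in }\overline{\R^2_+}\setminus\{0\}.
\end{equation}
The limit $W_0\not\equiv0$ is homogeneous of degree $\gamma$, and its even reflection is a weak solution of $\operatorname{div}(|y|^{1-2s}\nabla W_0)=0$ in $\R^2$. (The result is stated in \cite{FF} for boundaries of dimension $N>2s$. We apply it with $N=2$ to a function which does not depend on the second variable.)

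\begin{proof}[Proof of Theorem \ref{thm:phase}]
(a) In view of Theorem \ref{thm:main}, only monotone solutions remain to be identified. The constant ones are $0$ and $\pm1$. If $u$ is nondecreasing and nonconstant, then $u'=K*(g'(u)u')>0$ by \eqref{integral}. Condition \eqref{layer} forces $b_\pm=\pm1$, so $u$ is a translate of $\omega$. Nonincreasing solutions are obtained by a change of sign.

(b) Since $\omega(\cdot+n)\to1$, we have $E[\pm\omega]=E[\pm1]=F(1)$. The rest is Lemma \ref{lem:monotone}.

(c) We may take $x_0=0$. Recall that $\omega'>0$ and that $v_L'$ vanishes only on $L\Z$. So if $u_1'(0)=u_2'(0)=0$, part (a) shows that both solutions equal $\varphi_t$ with $t=u_1(0)$.

Suppose now that $u_1'(0)=u_2'(0)\ne0$ and that $w=u_1-u_2\not\equiv0$. Then
\begin{equation}\label{distinct}
u_1(\cdot+h)\not\equiv u_2\quad\text{for all small }|h|,
\end{equation}
because $u_1(h)\ne u_2(0)$ for small $h\ne0$.

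Let $N_i(\cdot,y)=P^{1+s}_y*u_i$. The functions $N_i$ and $\partial_xN_i$ are continuous up to $y=0$. At the origin, $N_1=N_2$ and $\partial_xN_1\ne0$. Hence, in a small half-disc $D^+$ centered at the origin, there is a continuous function $h(x,y)$ with
$$
N_1(x+h,y)=N_2(x,y),\qquad |h|\le C|N_1-N_2|(x,y).
$$
By \eqref{dy}, the first relation says that $\partial_y\cP(u_1(\cdot+h)-u_2)$ vanishes at $(x,y)$, where $h=h(x,y)$ is regarded as a fixed number. We know that $u_2\in\cK_1$. So Theorem \ref{thm:key} and \eqref{distinct} give
$$
\partial_xU_1(x+h,y)-\partial_xU_2(x,y)\ne0\quad\text{in }D^+ .
$$
This continuous function has a constant sign $\sigma\in\{\pm1\}$ in $D^+$. Using $|\partial_{xx}U_1|\le\|u_1''\|_\infty$ and \eqref{dy} again, we obtain
\begin{equation}\label{almost}
\sigma W_x\ge-C|h|\ge-C\big(|W|+y|W_y|\big)\quad\text{in }D^+ .
\end{equation}

By \eqref{conjugate}, $W$ satisfies the boundary condition $-y^{1-2s}W_y=qW$, where $q=\kappa_s\int_0^1f'(u_2+\tau w)\,d\tau$ is of class $C^1$. It has finite energy near the origin, because $W_x$ and $y^{1-2s}W_y$ are bounded. So \eqref{blowup} applies. By interior estimates, the convergence also holds in $C^1_{\rm loc}(\R^2_+)$. For $W_r=r^{-\gamma}W(r\,\cdot)$, inequality \eqref{almost} reads
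$$
\sigma\,\partial_xW_r\ge-Cr\big(|W_r|+y|\partial_yW_r|\big).
$$
Therefore $\sigma\,\partial_xW_0\ge0$.

For each $b>0$, the function $\sigma(W_0(x+b,y)-W_0(x,y))$ is then a nonnegative entire solution of $\operatorname{div}(|y|^{1-2s}\nabla\,\cdot)=0$. It is constant by the Harnack inequality of \cite{FKS}. It follows that $W_0=\alpha x+\psi(y)$. The function $\psi$ is an even solution of $(|y|^{1-2s}\psi')'=0$, so it is constant. By homogeneity, either $\gamma=0$ and $W_0$ is a nonzero constant, or $\gamma=1$ and $W_0=\alpha x$ with $\alpha\ne0$. Evaluating \eqref{blowup} at $(1,0)$, we get $w(0)\ne0$ in the first case and $w'(0)\ne0$ in the second. Both contradict our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:models}]
Let $f$ be odd and locally Lipschitz, let $u\not\equiv0$ be a bounded solution, and put $M=\|u\|_\infty$. Changing the sign of $u$ if necessary, we have $M=\sup u$. Use \eqref{integral} with $\Lambda$ larger than the Lipschitz constant of $f$ in $[-M,M]$. It gives $\Lambda M\le g(M)$, that is, $f(M)\ge0$.

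For $f(u)=u-u^3$ this means $M\le1$, and (a) follows from Theorem \ref{thm:phase}(a).

In (c), if $f(M)>0$ we modify $f$ outside $[-M,M]$, keeping it odd and keeping $f(t)/t$ strictly decreasing, so that it vanishes at some $\rho>M$. If $f(M)=0$ we take $\rho=M$. Then Theorem \ref{thm:main} applies to $u/\rho$, with the nonlinearity $f(\rho t)/\rho$.

For (b) we use Theorem \ref{thm:main}(c). A nonconstant monotone solution has a nonvanishing derivative, as above. By \eqref{layer}, its limits are consecutive odd integers. So it is a translate of $2k\pm\omega$ for some $k\in\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
The Dirichlet-to-Neumann map of $B$ multiplies $e^{ik\theta}$ by $|k|$. So the boundary values of the solutions are exactly the $2\pi$-periodic solutions of $(-\Delta)^{1/2}u=\lambda(u-u^3)$. These satisfy $|u|\le1$ by the preceding proof, and $L_0=\pi/\lambda$. By Theorem \ref{thm:main}, the nonconstant ones are the translates of $v_{\pi/k}$ with $\pi/k>\pi/\lambda$.
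\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
By standard regularity theory \cite{RS,Si}, $u$ belongs to $C^s(\R)\cap H^s_{\rm loc}(\R)\cap C^2(0,+\infty)$ and is Lipschitz in $[1,+\infty)$.

\smallskip
\noindent{\it Step 1. Proof of {\rm(a)} and of the bound on $\ell_0$.} We argue as in \cite[Theorem 3.2]{BDGQ}. By \cite[Theorem 2.1]{BDGQ}, $u_*$ is the maximal solution of \eqref{P+} below $1$. Hence $|u|\le u_*$, and so $|\ell_0|\le\ell_*$. The nonnegative functions $u_*\mp u$ satisfy $(-\Delta)^sw\ge-\Lambda w$ in $(0,+\infty)$. By Hopf's lemma \cite{GS}, each of them either vanishes identically or satisfies $\liminf_{x\to0^+}w(x)/x^s>0$. This proves (a).

\smallskip
\noindent{\it Step 2. The energy equals $\frac12\Gamma(1+s)^2\ell_0^2$ in $(0,+\infty)$.} It is constant there by Lemma \ref{lem:energy}. Let $u_a(x)=a^{-s}u(ax)$, so that $\Psi[u](a)=\Psi[u_a](1)$. As $a\to0^+$ we have $u_a\to\ell_0x_+^s$, with $|u_a|\le Cx_+^s$ and $|(-\Delta)^su_a|\le Ca^s$ in $(0,+\infty)$. By interior estimates, the $u_a$ are bounded in $C^\alpha([\frac12,2])$ for some $\alpha\in(s,1)$. Dominated convergence in \eqref{energy} gives
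$$
E[u]=\ell_0^2\,\Psi[x_+^s](1).
$$
We apply this to $u_*$, whose energy is $F(1)$ because $u_*(\cdot+n)\to1$. By \eqref{lstar}, $\Psi[x_+^s](1)=\frac12\Gamma(1+s)^2$.

\smallskip
\noindent{\it Step 3. Proof of {\rm(b)}.} If $x_n\to+\infty$, a subsequence of $u(\cdot+x_n)$ converges to a solution $v\in\cS_1$ with $E[v]=E[u]$. When $0<|\ell_0|<\ell_*$, this number lies in $(0,F(1))$. By Theorem \ref{thm:phase}, $v$ is then a translate of the unique $v_L$ with that energy. This proves (b).

\smallskip
\noindent{\it Step 4. Proof of {\rm(c)}.} Let $\ell_0=0$. The argument of Step 3 gives $u(x)\to0$ as $x\to+\infty$. Since $|u|\le u_*<1$, we have $\|u\|_\infty<1$. By \eqref{f1}, there is $\theta>0$ with
\begin{equation}\label{coercive}
2F(u)\ge uf(u)\ge\theta u^2 .
\end{equation}
Moreover $E[u](a)=0$ for every $a\ne0$. For $a>0$ this is Step 2, and for $a<0$ it is clear from \eqref{energy}.

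Let $\chi(x)=(1+\varepsilon^2x^2)^{-s-\frac12}$. By scaling, for each fixed $\delta>0$,
\begin{equation}\label{weight}
|(-\Delta)^s\chi(x)|+\int_{|x-\xi|>\delta/\varepsilon}\frac{\chi(x)+\chi(\xi)}{|x-\xi|^{1+2s}}\,d\xi\le C\varepsilon^{2s}\chi(x),
\end{equation}
with $C$ independent of $\varepsilon$. On $\{\xi<x\}$ consider the measure
$$
d\mu=\frac{c_s}{2}\,\frac{(u(x)-u(\xi))^2}{(x-\xi)^{1+2s}}\,d\xi\,dx,
$$
and put $A=\iint(\chi(x)+\chi(\xi))\,d\mu$ and $B=\int\chi u^2$. Both are finite. Testing the equation with $\chi u$ gives
\begin{equation}\label{test}
A=\int\chi\,uf(u)-\frac12\int u^2(-\Delta)^s\chi\le\int\chi\,uf(u)+C\varepsilon^{2s}B .
\end{equation}
Let $\overline\chi(x,\xi)$ be the mean value of $\chi$ on $[\xi,x]$. Multiply $E[u](a)=0$ by $\chi(a)$ and integrate, using \eqref{psi}:
$$
0=\int\chi F(u)+(1+2s)\iint\overline\chi\,d\mu-A .
$$
Since $|\chi'|\le C\varepsilon\chi$, there is $\delta=\delta(s)>0$ such that
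$$
(1+2s)\overline\chi\ge\frac{1+s}{2}\,(\chi(x)+\chi(\xi))\quad\text{for }0<x-\xi\le\delta/\varepsilon .
$$
By \eqref{weight}, the region $x-\xi>\delta/\varepsilon$ contributes at most $C\varepsilon^{2s}B$ to $A$. Using \eqref{coercive} and \eqref{test}, we conclude that
$$
0\ge\int\chi F(u)-\frac{1-s}{2}A-C\varepsilon^{2s}B\ge\frac s2\int\chi\,uf(u)-C\varepsilon^{2s}B\ge\Big(\frac{s\theta}{2}-C\varepsilon^{2s}\Big)B .
$$
For small $\varepsilon$ this forces $B=0$, that is, $u\equiv0$.
\end{proof}

\appendix

\section{Critical values under a positive perturbation}

It is classical that a critical point of a nonconstant solution of a planar equation such as \eqref{axial} has negative index, and therefore survives small perturbations. The next lemma also tells in which direction the critical value moves. The critical point is allowed to be degenerate.

\begin{lemma}\label{lem:perturb}
Let $D\subset\R^2_+$ be an open disc with center $z_0$. Let $\Theta$ be a nonconstant solution of \eqref{axial} in $D$ with $\nabla\Theta(z_0)=0$. Let $\eta_n$ be positive solutions of \eqref{axial} in $D$ with $\eta_n(z_0)\to0$. Then for all large $n$ there is $z_n\in D$ such that
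$$
\nabla(\Theta+\eta_n)(z_n)=0\qquad\text{and}\qquad(\Theta+\eta_n)(z_n)>\Theta(z_0).
$$
\end{lemma}

\begin{proof}
Let $D'$ be the concentric disc of half the radius. By the Harnack inequality and interior gradient estimates, there is $C_1$, independent of $n$, such that
\begin{equation}\label{harnack}
|\nabla\eta_n|\le C_1\eta_n\quad\text{in }D',
\end{equation}
and $\eta_n\to0$ in $C^1(\overline{D'})$.

The function $\Theta$ is real analytic. Let $H$ be the first nonzero homogeneous term in the Taylor expansion of $\Theta-\Theta(z_0)$ at $z_0$, and let $m\ge2$ be its degree. The terms of degree $m-2$ in \eqref{axial} give $\Delta H=0$. So, in complex notation, $H=\operatorname{Re}(\alpha(z-z_0)^m)$ with $\alpha\ne0$, and $|\nabla H|=m|\alpha||z-z_0|^{m-1}$. Consequently, for $z\ne z_0$ near $z_0$, we have $\nabla\Theta(z)\ne0$ and
\begin{equation}\label{loj}
|\Theta(z)-\Theta(z_0)|\le C_2|z-z_0|\,|\nabla\Theta(z)| .
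\end{equation}
Moreover, on small circles centered at $z_0$ the field $\nabla\Theta$ has the same degree as $\nabla H$, namely $1-m\ne0$.

Fix $r>0$ so small that these properties hold in $\overline{B_r(z_0)}\subset D'$ and that $C_1C_2r<1$. For large $n$, the field $\nabla(\Theta+\eta_n)$ also has degree $1-m$ on $\partial B_r(z_0)$. It therefore vanishes at some $z_n\in B_r(z_0)$. At that point $|\nabla\Theta|=|\nabla\eta_n|$, and \eqref{harnack} and \eqref{loj} give
$$
\Theta(z_n)+\eta_n(z_n)-\Theta(z_0)\ge(1-C_1C_2r)\,\eta_n(z_n)>0 .\qedhere
$$
\end{proof}

\end{document}
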